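# Kähler–Einstein metrics with normal crossing cone singularities: curvature, asymptotics and Chern numbers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We establish the higher regularity theory of Kähler–Einstein metrics with cone singularities along a simple normal crossing divisor, for arbitrary cone angles in $(0,2\pi)$. We prove a curvature estimate with optimal exponents, a necessary and sufficient condition for bounded curvature, and a complete asymptotic expansion at all crossings. We deduce that all Chern forms of the metric are integrable and represent the Chern classes of the pair. Equality in the Miyaoka–Yau inequality then characterizes cone manifolds modelled on complex space forms, for arbitrary real weights.

## 1. Introduction

Let $X$ be a complex manifold of dimension $n\ge2$, let $D=\sum D_i$ be a simple normal crossing divisor, and let $\beta_i\in(0,1)$. Write $dd^c=\sqrt{-1}\,\partial\bar\partial$. Coordinates centred at a point are *adapted* if $D=\{z_1\cdots z_k=0\}$; we number the components accordingly. A *Kähler–Einstein cone metric* is a Kähler metric $\omega$ on $X\setminus D$ with $\operatorname{Ric}\omega=\lambda\omega$ that is locally uniformly equivalent to
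$$\omega_\beta=dd^cR^2,\qquad R^2=\sum_{i\le k}|z_i|^{2\beta_i}+\sum_{j>k}|z_j|^2 .$$
We assume no other regularity. For compact $X$, the Chern classes of the pair are defined by
$$c(X,\beta)=c(X)\prod_i\frac{1+\beta_iD_i}{1+D_i}.$$
On a compact Kähler manifold, such metrics exist when $c_1(X,\beta)$ is negative, and in every Kähler class when it is zero. This is due to Guenancia–Păun [GP], following [CGP].

### Previous results

Suppose first that $D$ is **smooth**. Donaldson [Do] proved Schauder estimates, and Brendle [Br] obtained bounded curvature for small angles. Jeffres–Mazzeo–Rubinstein [JMR] proved a complete asymptotic expansion, refined by Yin–Zheng [YZ]. Song–Wang [SW] deduced the bound $|\mathrm{Rm}|=O(1+|z_1|^{1-2\beta})$ and a Chern–Weil formula.

Arezzo–Della Vedova–La Nave [ADL] studied when the curvature is bounded for $\beta>1/2$, and recorded Donaldson's suggestion that this is governed by a holomorphic splitting of $TX|_D$. For $\beta>1/2$, de Borbon [dB1] recently showed that along the $z_1$-axis of suitable adapted coordinates at $p\in D$,
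$$R_{a\bar1b\bar1}=\frac{\beta-1}{\bar z_1}\,\mathrm{II}_{ab}(p)+o(|z_1|^{-1})\qquad(a,b\ge2).\tag{1.1}$$
Here $\mathrm{II}$ is a second fundamental form of $D$, which vanishes identically exactly when the normal line field is holomorphic. Thus $\mathrm{II}=0$ is necessary for bounded curvature. The reader may take (1.1) as the definition of $\mathrm{II}$. Metrics of constant holomorphic sectional curvature near a smooth divisor are classified in [dB2].

At **crossings**, the known regularity for general angles is Hölder continuity of the metric [GP], together with linear Schauder estimates [GS, dBE]. An extension of [JMR] to normal crossings was announced in [MR], but to my knowledge no proof of an expansion has appeared. The Miyaoka–Yau inequality, a principal motivation of Tian [Ti] for introducing these metrics, was recently proved for real weights by de Borbon [dB3]. His proof uses parabolic stability and avoids curvature integrals. The equality case is known for the orbifold weights $\beta_i=1/m_i$; see [CGG].

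### Results

Throughout, $\omega$ is a Kähler–Einstein cone metric. The first three theorems are local.

**Theorem A (curvature).** *Near the centre of an adapted chart,*
$$|\mathrm{Rm}(\omega)|\le C\prod_{i\le k,\ \beta_i>1/2}|z_i|^{1-2\beta_i}.$$
*The constant depends only on $n$, the angles, $\lambda$, the size of the chart and the constant of uniform equivalence. In particular, the curvature is locally bounded if all $\beta_i\le1/2$, and it is always locally in $L^p$ for some $p>2$.*

By (1.1) the exponents are optimal. Example 6.3 shows that the product rate is attained at a double point.

**Theorem B (bounded curvature).** *The curvature is locally bounded on $X$, crossings included, if and only if $\mathrm{II}$ vanishes on $D_i\setminus\bigcup_{j\ne i}D_j$ for every $i$ with $\beta_i>1/2$.*

For the expansion, put $r_i=|z_i|^{\beta_i}$, $\theta_i=\arg z_i$, $y=(z_{k+1},\dots,z_n)$, and
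$$x_1=r_1/r_2,\quad\dots,\quad x_{k-1}=r_{k-1}/r_k,\quad x_k=r_k .$$
The region $\{x_1,\dots,x_{k-1}<2\}$ and its analogues for the other orderings cover the complement of $D$ near the origin. They are the charts of the iterated real blow-up of the strata of $D$. Let $\Lambda=\mathbb N+\sum_i\mathbb N\beta_i^{-1}$, where $0\in\mathbb N$. Let $\widehat\Lambda$ be the additive monoid generated by the positive elements of $\Lambda-2$. It is locally finite and contains $\Lambda$.

**Theorem C (expansion).** *Every bounded local potential $\varphi$ of $\omega$ is polyhomogeneous on the iterated blow-up. Precisely, for each $N$ there is a nonzero polynomial $b_N$ with roots in $\widehat\Lambda$ such that, in the above region near the origin,*
$$Z\varphi=O(1),\qquad Z\,b_N(x_m\partial_{x_m})\varphi=O(x_m^N)\quad(1\le m\le k)\tag{1.2}$$
*for every product $Z$ of the fields $x_i\partial_{x_i},\partial_{\theta_i},\partial_y,\partial_{\bar y}$.*

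Condition (1.2) is the standard characterization of polyhomogeneity on a manifold with corners [Me]. Integrating these ordinary differential equations gives
$$\varphi\sim\sum_{s\in\widehat\Lambda^k}\ \sum_{|l|\le l(s)}a_{s,l}(\theta,y)\,x^s(\log x)^l$$
with smooth coefficients, together with compatible expansions at every face.

**Theorem D (Chern–Weil).** *Let $X$ be compact Kähler. Every polynomial in $\omega$ and its Chern forms is integrable, is closed as a current on $X$, and represents the same polynomial in $[\omega]$ and the classes $c_p(X,\beta)$. In particular,*
$$\big(2(n+1)c_2(X,\beta)-n\,c_1(X,\beta)^2\big)\cdot[\omega]^{n-2}=\frac{n+1}{4\pi^2n(n-1)}\int_{X\setminus D}|\mathrm{Rm}^\circ|^2\,\omega^n,\tag{1.3}$$
*where $\mathrm{Rm}^\circ_{i\bar jk\bar l}=R_{i\bar jk\bar l}-\frac{\lambda}{n+1}(g_{i\bar j}g_{k\bar l}+g_{i\bar l}g_{k\bar j})$, and $|\cdot|^2$ is the sum of the squared moduli of these components in a unitary frame.*

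**Theorem E (uniformization).** *The left side of (1.3) vanishes if and only if every point has adapted coordinates in which*
$$\omega=\tfrac{n+1}{\lambda}\,dd^c\log\big(1+\tfrac{\lambda}{n+1}R^2\big),$$
*read as $dd^cR^2$ when $\lambda=0$. Consequently, for compact Kähler $X$ and arbitrary real $\beta_i\in(0,1)$, writing $c_p=c_p(X,\beta)$:*

1. *If $c_1<0$, then $X$ carries a complex hyperbolic cone metric with these angles if and only if $(2(n+1)c_2-nc_1^2)\cdot c_1^{n-2}=0$.*
2. *If $c_1=0$, then a Kähler class $\Omega$ contains a flat cone metric with these angles if and only if $c_2\cdot\Omega^{n-2}=0$.*

### Method

A subharmonic function shows that the distance from $\omega$ to the flat model is controlled *linearly* by the sup norm of a potential (Lemma 3.1). We use this to construct Bochner-type normal coordinates at every stratum. Because the estimates are linear, the gains at successive strata multiply, and this gives the optimal exponents.

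Comparison with harmonic functions on a tangent cone follows ideas of [HS, CS, dBE]. The choice of scale in Lemma 3.2 is borrowed from harmonic map theory [GH]. Section 8 is in the spirit of Mumford's good metrics [Mu]. We do not use the results of [ADL].

## 2. The flat model

Fix $\beta\in(0,1]^n$ and put $I=\{i:\beta_i<1\}$, $\gamma_i=1/\beta_i$ and $D=\{\prod_{i\in I}z_i=0\}\subset\mathbb C^n$. Set
$$r_i=|z_i|^{\beta_i},\qquad R^2=\sum_{i=1}^nr_i^2,\qquad R_I^2=\sum_{i\in I}r_i^2,\qquad \rho=\min\big(1,\min_{i\in I}r_i\big),$$
and $B_t=\{R<t\}$. Degrees of homogeneity refer to the dilations $\delta_tz=(t^{\gamma_i}z_i)$.

A *sector* is a set on which each $\arg z_i$, $i\in I$, ranges over an interval of length $\pi/2$. On a sector, $w_i=z_i^{\beta_i}$ are Euclidean coordinates for $\omega_\beta$ with convex image. Norms, the connection $\nabla$ and the Laplacian $\Delta=\sum\partial_{w_i}\partial_{\bar w_i}$ refer to $\omega_\beta$. We write $\Delta_\omega=\operatorname{tr}_\omega dd^c$.

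The group $\mathcal G=(\mathbb C^*)^I\times GL(n-|I|,\mathbb C)$ acts linearly, commutes with dilations and preserves $\nabla$. For $i\in I$, monodromy around $z_i=0$ multiplies $dw_i$ by $e^{2\pi\sqrt{-1}\beta_i}\ne1$ and fixes the other $dw_j$. Hence every $\nabla$-parallel Kähler form is $A^*\omega_\beta$ for some $A\in\mathcal G$.

Let $\mathcal E(K)$ be the set of Kähler metrics on $B_1\setminus D$ with
$$K^{-1}\omega_\beta\le\omega\le K\omega_\beta,\qquad \operatorname{Ric}\omega=\lambda\omega,\qquad|\lambda|\le1.$$
For $t\le1$, the rescaled metric $\omega_t=t^{-2}\delta_t^*\omega$ lies in $\mathcal E(K)$ and has Einstein constant $t^2\lambda$. Put
$$\varepsilon(\omega)=\sup_{B_1\setminus D}|\omega-\omega_\beta|+|\lambda|.$$
Constants $c,C>0$ depend only on $n,\beta,K$ and any order of differentiation or expansion involved. The classical interior estimates for Kähler–Einstein metrics, applied on balls of radius $c\rho$, give
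$$|\nabla^m\omega|\le C\rho^{-m}\quad\text{on any fixed smaller ball.}\tag{2.1}$$

**Model balls.** Suppose $t\le c\min\{r_i(q):i\in I,\ q_i\neq0\}$. The metric ball $B(q,t)$ is then holomorphically isometric to the ball $B_t$ of the model in which $\beta_i$ is replaced by $1$ whenever $q_i\ne0$. A compact set disjoint from $\{R_I=0\}$ is covered by the concentric halves of finitely many such balls, all with fewer singular factors. This permits induction on $|I|$. We use the same set $\Lambda$ for all these models.

**Weak solutions.** In the coordinates $r_ie^{\sqrt{-1}\theta_i}$, all our metrics are uniformly Euclidean and $D$ has zero capacity. Logarithmic cutoffs therefore show that a bounded function satisfying $\Delta_\omega v\ge g\ge-C$ off $D$ lies in $W^{1,2}_{\rm loc}$ and satisfies this inequality weakly across $D$. So De Giorgi–Nash–Moser theory applies [HL, Ch. 4]. We use the Hölder estimate, the weak Harnack inequality, and the local bound of a nonnegative subsolution by its $L^p$ mean for any $p>0$.

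**Lemma 2.1.** *Let $\eta$ be a closed real $(1,1)$-form on $B_1\setminus D$ with $|\eta|\le\varepsilon$. On any fixed smaller ball, $\eta=dd^cu$ with $|u|\le C\varepsilon$.*

*Proof.* There are cutoffs vanishing near $D$, tending to $1$, whose gradients tend to zero in $L^1$. Hence $\eta$ extends as a closed current. Since $B_1$ is pseudoconvex and contractible, $\eta$ has a potential $u$ with $L^1$ norm $O(\varepsilon)$ on a smaller ball. Both functions $C\varepsilon R^2\pm u$ are plurisubharmonic, so the submean inequality bounds them above by $C\varepsilon$. ∎

If $\varphi$ is a bounded potential of $\omega\in\mathcal E(K)$, then
$$f:=\log(\omega^n/\omega_\beta^n)=h-\lambda\varphi,\tag{2.2}$$
where $h$ is bounded and pluriharmonic off $D$, hence pluriharmonic across $D$.

**Harmonic functions.** Let $\mathcal P=\bigoplus_{s\in\Lambda}\mathcal P_s$ be the span, graded by degree, of the *monomials*
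$$z^a\bar z^b\prod_ir_i^{2e_i}=w^p\bar w^q,\qquad a,b,e\in\mathbb N^n,\quad a_ib_i=0.\tag{2.3}$$
Here $p_i=a_i\gamma_i+e_i$ and $q_i=b_i\gamma_i+e_i$, and the degree is $|p|+|q|$. Every nonzero exponent is at least $1$, so a monomial of degree $s$ has gradient $O(R^{s-1})$.

The space $\mathcal P$ is preserved by $\Delta$ and by multiplication by $R^2$. If $H$ is harmonic of degree $s$, then
$$\Delta(R^{2j}H)=j(j+n-1+s)R^{2j-2}H.\tag{2.4}$$
As for spherical harmonics, induction on degree shows that each element of $\mathcal P$ is a sum of terms $R^{2j}H$ with $H\in\mathcal P$ harmonic. By Fourier series in the angles and the Weierstrass theorem in the $r_i^2$, the space $\mathcal P$ is dense in $L^2(S)$, where $S=\{R=1\}$. Thus the homogeneous harmonic elements of $\mathcal P$ give a complete system of eigenfunctions on $S$.

**Lemma 2.2.** *Let $s>2$, $s\notin\Lambda$. If $|v|\le M$ and $|\Delta v|\le MR^{s-2}$ on $B_1\setminus D$, then $v=H+O(MR^s)$. Here $H\in\mathcal P$ is harmonic, has degrees less than $s$, and has coefficients $O(M)$.*

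*Proof.* Solving a Dirichlet problem, write $v=H_j+O(M2^{-js})$ on $B_{2^{-j}}$ with $H_j$ harmonic. Put $H_{-1}=0$ and expand $H_j-H_{j-1}$ in homogeneous harmonic functions. Its component of degree $e<s$ is $O(M2^{-js}(2^jR)^e)$. By orthogonality and the local sup bound, the sum of its other components is $O(M2^{-js}(2^jR)^{s'})$, where $s'=\min(\Lambda\cap(s,\infty))$. Let $H$ be the sum over all $j$ of the components of degree less than $s$. For $R\asymp2^{-m}$, sum the first bound over $j>m$ and the second over $j\le m$. ∎

## 3. Two estimates from subharmonic functions

**Lemma 3.1.** *Let $\omega=\omega_\beta+dd^cu\in\mathcal E(K)$ and $\varepsilon=\sup_{B_1}|u|+|\lambda|$. Then for all $m\ge0$,*
$$|\nabla^m(\omega-\omega_\beta)|\le C\varepsilon\rho^{-m}\quad\text{on }B_{1/2}\setminus D.$$

*Proof.* By (2.1) we may assume $\varepsilon\le1$. Use (2.2) with $\varphi=R^2+u$.

*Step 1: $h=O(\varepsilon)$.* Let $\mu_i$ be the eigenvalues of $\omega$ relative to $\omega_\beta$. From $1-\mu^{-1}\le\log\mu\le\mu-1$ we get
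$$\Delta_\omega u\le f\le\Delta u .$$
Integrate the right inequality against radial bump functions supported off $D$. The mean value property gives $h\le C\varepsilon$ on each compact subset of $B_1\setminus D$. The maximum principle on polydiscs then gives $h\le C\varepsilon$ on $B_{0.95}$.

For a fixed bump function $\chi\ge0$ supported in $B_{1/2}\setminus D$, the left inequality gives
$$\int\chi f\,\omega^n\ge\int u\,\Delta_\omega\chi\;\omega^n\ge-C\varepsilon.$$
So $h\ge-C\varepsilon$ somewhere in $B_{1/2}$. Harnack's inequality for $C\varepsilon-h$ yields $|h|+|f|\le C\varepsilon$ on $B_{0.9}$.

*Step 2: a crude bound.* The function $u$ solves the linear equation
$$\Big(\int_0^1\Delta_{(1-\tau)\omega_\beta+\tau\omega}\,d\tau+\lambda\Big)u=h-\lambda R^2 .$$
By (2.1) and the ordinary Schauder estimates on balls of radius $c\rho$, we have $|\nabla^mu|\le C\varepsilon\rho^{-m}$ on $B_{0.8}$. This proves the lemma when $I=\emptyset$. In general it gives $|\omega-\omega_\beta|\le C\varepsilon\rho^{-2}$.

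*Step 3: removing the weight.* Put
$$\Psi=\log\big(\tfrac1n\operatorname{tr}_\omega\omega_\beta\big)+\tfrac1nf .$$
Since $\omega_\beta$ is flat, the Chern–Lu inequality gives $\Delta_\omega\log\operatorname{tr}_\omega\omega_\beta\ge\lambda$. Also $\Delta_\omega f=-n\lambda$. Hence $\Psi$ is a bounded $\omega$-subharmonic function.

Now $\Psi$ is the logarithm of the ratio of the arithmetic and geometric means of the numbers $\mu_i^{-1}\in[K^{-1},K]$. Therefore
$$c\sum_i(\mu_i-e^{f/n})^2\le\Psi\le C|\omega-\omega_\beta|^2\le C\varepsilon^2\rho^{-4}.$$
Since $\rho^{-1}$ is integrable, the local sup bound with exponent $1/4$ gives
$$\sup_{B_{0.7}}\Psi\le C\Big(\int_{B_{0.8}}\Psi^{1/4}\Big)^4\le C\varepsilon^2 .$$
Together with $|f|\le C\varepsilon$, this proves the case $m=0$. For $m\ge1$, rescale a ball of radius $c\rho$ to unit size, and apply Lemma 2.1 and the case $I=\emptyset$. ∎

**Lemma 3.2.** *Given $\varepsilon_0>0$, there is $t_0>0$ with the following property. For every $\omega\in\mathcal E(K)$ there are $t\in[t_0,1]$ and $A$ in a fixed compact subset of $\mathcal G$ with $\varepsilon((A^*\omega)_t)\le\varepsilon_0$.*

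*Proof.* Put $v=\operatorname{tr}_\omega\omega_\beta+R^2$. The Chern–Lu identity gives
$$\Delta_\omega v\ge c|\nabla\omega|^2+(\lambda+1)\operatorname{tr}_\omega\omega_\beta\ge c|\nabla\omega|^2.$$
Let $M(t)=\sup_{B_t}v$. Test against a cutoff $\chi(R^2/t^2)$, whose $\omega$-Laplacian is $O(t^{-2})$, and apply the weak Harnack inequality to $M(4t)-v$:
$$t^{2-2n}\int_{B_t}|\nabla\omega|^2\le Ct^{-2n}\int_{B_{2t}}(M(4t)-v)\le C\big(M(4t)-M(t)\big).$$
The right side telescopes over the scales $4^{-l}$. So for each $j$, the left side is at most $C/j$ for some $t\in[4^{-2j},4^{-j}]$.

Suppose that $\omega^{(j)}$ violates the lemma with $t_0=5^{-2j}$, and rescale it by the scale just found. By (2.1), a subsequence converges smoothly off $D$ to a parallel Kähler form $\omega'$. The Einstein constants tend to zero.

By Lemma 2.1, the differences from $\omega'$ have uniformly bounded potentials. These have bounded Laplacians, so a subsequence converges locally uniformly. The limit is pluriharmonic, and after subtracting it the potentials tend to zero. Choose $A\in\mathcal G$ with $A^*\omega'=\omega_\beta$. Lemma 3.1 shows that the pulled-back metrics converge uniformly to $\omega_\beta$ on a fixed ball. For large $j$ this is a contradiction. ∎

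## 4. Normal coordinates

Fix $\omega\in\mathcal E(K)$ and put $\varepsilon=\varepsilon(\omega)$, so that $\varepsilon\le C$. We say that $(H_s)$ holds in a coordinate system if
$$\omega=dd^c(R^2+u),\qquad|u|\le C\varepsilon R^s\quad\text{on }B_c.$$
For $2<s\le4$, Lemma 3.1 applied to the rescalings shows that $(H_s)$ implies
$$\varepsilon(\omega_t)\le C\varepsilon t^{s-2}\qquad(t\le c).\tag{4.1}$$

**Lemma 4.1.** *There is $\alpha>0$, with $\Lambda\cap(2,2+\alpha]=\emptyset$, such that $(H_{2+\alpha})$ holds after a change of coordinates in a fixed compact subset of $\mathcal G$.*

*Proof.* Choose $\mu\in(0,1)$ with $\Lambda\cap(2,2+\mu]=\emptyset$. Suppose first that $\varepsilon\le\varepsilon_0$, where $\varepsilon_0$ is small. Take $u=O(\varepsilon)$ from Lemma 2.1. By (2.2), $h=O(\varepsilon)$ and
$$\Delta u=h(0)+O(\varepsilon R)+O(\varepsilon^2).$$
Remove the last term by solving a Dirichlet problem, subtract $h(0)R^2/n$, and apply Lemma 2.2. We obtain
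$$u=P+O(\varepsilon R^{2+\mu}+\varepsilon^2),$$
where $P\in\mathcal P$ has degrees at most $2$ and coefficients $O(\varepsilon)$.

A monomial of degree at most $2$ is pluriharmonic or has $|p|=|q|=1$, so $dd^cP$ is parallel. Choose $A=1+O(\varepsilon)$ in $\mathcal G$ with $A^*(\omega_\beta+dd^cP)=\omega_\beta$. For small $\vartheta$, Lemma 3.1 gives
$$\varepsilon((A^*\omega)_\vartheta)\le C(\vartheta^\mu+\varepsilon\vartheta^{-2})\,\varepsilon.$$
Fix $\vartheta$, and then $\varepsilon_0$, so that the right side is at most $\varepsilon/2$.

Iterate this step. The products of the linear maps converge, with error $O(2^{-j}\varepsilon)$ after $j$ steps. In the limiting coordinates, $|\omega-\omega_\beta|\le C\varepsilon R^\alpha$ for some $\alpha\in(0,\mu]$. By Lemmas 2.1 and 2.2, this difference has a potential $H+O(\varepsilon R^{2+\alpha})$, where $H$ has degrees at most $2$. Rescaling and passing to the distributional limit shows that the parallel form $dd^cH$ is zero. So we may discard $H$.

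If $\varepsilon>\varepsilon_0$, first apply Lemma 3.2. ∎

We fix one $\alpha$ that works for all of the finitely many models. Note that $\alpha<1$, and that $\alpha<\gamma_i-1$ for $i\in I$.

Call a monomial (2.3) *trivial* if $|p|\le1$ or $|q|\le1$. Up to conjugation, the trivial monomials are
$$z^a,\qquad z^a\bar z_j\ \ (j\notin I),\qquad z^ar_i^2\ \ (i\in I).$$
They are exactly the monomials annihilated by the linearized curvature operator
$$\mathcal R(P)=\big(\partial_{w_i}\partial_{\bar w_j}\partial_{w_k}\partial_{\bar w_l}P\big)_{i,j,k,l}.$$
If $1<|q|<2$, then $\bar w^q=\bar z_i$ for some $i\in I$, and similarly for $p$. Since $a_ib_i=0$, every nontrivial monomial has degree at least
$$s_*=\min\{4,\ 2+\gamma_i,\ \gamma_i+\gamma_j:\ i,j\in I,\ i\ne j\}\in\Lambda,$$
where the terms $2+\gamma_i$ are included for all $i\in I$. With $\kappa_i=\max(0,2-\gamma_i)$, we have
$$s_*-4+\sum_{i\in I}\kappa_i\ge0.\tag{4.2}$$

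For $2<s\le4$, choose $s'\notin\Lambda$ with $s+\frac{s-2}2<s'<2s-2$. Let $s^+$ be the smaller of $s'$ and the first element of $\Lambda$ above $s$.

Call a holomorphic coordinate change $F$ *admissible* if it fixes $0$, if $F$ and $F^{-1}$ are defined on a ball $B_c$, and if
$$F^*\omega_\beta\asymp\omega_\beta,\qquad R\circ F\asymp R,\qquad r_i\circ F\asymp r_i\quad(i\in I)$$
with uniform constants.

**Lemma 4.2.** *Suppose $(H_s)$ holds with $2<s\le4$. Then $u=P+O(\varepsilon R^{s^+})$, where $P\in\mathcal P$ is real and homogeneous of degree $s$, possibly zero, with coefficients $O(\varepsilon)$. Moreover,*
$$t^{2-s}\,\mathrm{Rm}(\omega_t)\to-\mathcal R(P)\quad\text{locally uniformly off }D\text{ as }t\to0.\tag{4.3}$$
*If $P$ is a combination of trivial monomials, then $(H_{s^+})$ holds after an admissible change.*

*Proof.* By (4.1) and (2.2), $h=O(\varepsilon)$ and
$$\Delta u=h-\lambda R^2+O(\varepsilon R^{2s-4}).$$
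Let $h_e$ be the homogeneous parts of the Taylor series of $h$. By (2.4), the function
$$u-\sum_{e<2s-4}\frac{R^2h_e}{n+e}+\frac{\lambda R^4}{2(n+1)}$$
has Laplacian $O(\varepsilon R^{2s-4})$. Lemma 2.2 shows that $u$ is an element of $\mathcal P$ with coefficients $O(\varepsilon)$, up to an error $O(\varepsilon R^{s'})$. By $(H_s)$ there are no terms of degree below $s$. This proves the first assertion.

By Lemma 3.1, the forms $t^{2-s}(\omega_t-\omega_\beta)$ are bounded in $C^\infty_{\rm loc}$ off $D$. Their potentials converge to $P$, so they converge smoothly to $dd^cP$. This gives (4.3).

If all monomials of $P$ are trivial, write
$$P=2\operatorname{Re}\Big(g+\sum_{j\notin I}g_j\bar z_j+\sum_{i\in I}g_ir_i^2\Big),$$
where $g,g_j,g_i$ are holomorphic polynomials of degrees $s,s-1,s-2$ respectively. Discard the pluriharmonic term $2\operatorname{Re}g$, and put
$$F_j=z_j-g_j\quad(j\notin I),\qquad F_i=z_i(1-\gamma_ig_i)\quad(i\in I).$$
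This map is admissible and moves points a distance $O(\varepsilon R^{s-1})$. Hence
$$R^2\circ F=R^2-P+O(\varepsilon^2R^{2s-2}),\qquad P\circ F=P+O(\varepsilon^2R^{2s-2}).$$
Thus $F^*\omega$ satisfies $(H_{s^+})$. ∎

Starting from $2+\alpha$, the iteration $s\mapsto s^+$ reaches $s_*$, and then $4$, in finitely many steps. Below degree $s_*$ all monomials are trivial. We have proved:

**Proposition 4.3.** *After an admissible change of coordinates, $(H_{s_*})$ holds.*

## 5. Curvature

Since $r_i^{-\kappa_i}=|z_i|^{1-2\beta_i}$ when $\beta_i>1/2$, the estimate in Theorem A follows from the next proposition by rescaling. The integrability statement follows from $\kappa_i<1$.

**Proposition 5.1.** *For $\omega\in\mathcal E(K)$, on $B_{1/2}\setminus D$,*
$$|\mathrm{Rm}(\omega)|\le C\varepsilon(\omega)\prod_{i\in I}r_i^{-\kappa_i},\qquad|\nabla\omega|\le C\varepsilon(\omega)\rho^{\alpha-1}.$$

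*Proof.* We induct on $|I|$, for all $K$ at once. The case $I=\emptyset$ follows from Lemmas 2.1 and 3.1. At points with $R_I\ge c$, use the inductive hypothesis on model balls.

Let $x$ be a point with $R_I(x)$ small. After translating the variables $z_j$, $j\notin I$, and rescaling by a fixed factor, we may assume $R(x)=R_I(x)$. Pass to the coordinates of Proposition 4.3 and put $t=2R(x)$. Then $\delta_{1/t}x$ lies in a fixed compact set $\{R=1/2,\ R_I\ge c\}$, and (4.1) gives $\varepsilon(\omega_t)\le C\varepsilon t^{s_*-2}$. Apply the inductive hypothesis to $\omega_t$ on model balls covering that set, and scale back:
$$|\mathrm{Rm}(\omega)|(x)\le Ct^{-2}\,\varepsilon t^{s_*-2}\prod_{i\in I}(r_i/t)^{-\kappa_i}\le C\varepsilon\prod_{i\in I}r_i^{-\kappa_i}.$$
The last step is (4.2). Admissible changes preserve this estimate.

For the second bound, use instead the linear coordinates of Lemma 4.1, which preserve $\nabla$. The same argument gives $|\nabla\omega|(x)\le Ct^{-1}\varepsilon t^\alpha(\rho/t)^{\alpha-1}=C\varepsilon\rho^{\alpha-1}$. ∎

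**Proof of Theorem B.** Necessity follows from (1.1). For sufficiency, we prove by induction on $|I|$ that $|\mathrm{Rm}(\omega)|\le C\varepsilon(\omega)$ on $B_{1/2}\setminus D$ whenever $\omega\in\mathcal E(K)$ satisfies the hypothesis.

It suffices to show that, for $s<4$, the function $P$ in Lemma 4.2 contains only trivial monomials. The iteration then reaches $(H_4)$, and the proof of Proposition 5.1 applies with $s_*$ replaced by $4$ and all $\kappa_i$ by $0$.

Suppose $I=\{1\}$. Nontrivial monomials of degree below $4$ exist only if $\beta_1>1/2$. They are $\bar z_1z_az_b$ with $a,b\ge2$, and their conjugates. So we need only treat $s=2+\gamma_1$, where the nontrivial part of $P$ is $2\operatorname{Re}(\bar z_1Q)$ for a quadratic form $Q(z_2,\dots,z_n)$. By (4.3), $\bar z_1R_{a\bar1b\bar1}$ tends along the $z_1$-axis to $(\beta_1-1)\partial_a\partial_bQ$.

The vanishing of this limit does not depend on the adapted coordinates. Indeed, for any change $F$ of adapted coordinates, $\delta_t^{-1}F\delta_t$ converges to an element of $\mathcal G$, so the limit in (4.3) changes only by that element. Hence $\mathrm{II}(0)=0$ and (1.1) give $Q=0$.

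Suppose $|I|\ge2$. By the inductive hypothesis, (4.1) and (4.3), the tensor $\mathcal R(P)$ is bounded near every smooth point of $D$. Each of its components is a combination of linearly independent functions $w^{p'}\bar w^{q'}$ of degree $s-4<0$. Any such function that occurs has $p_i'+q_i'<0$ for some $i$, necessarily in $I$. The terms with the most negative value of $p_i'+q_i'$ would then make the component unbounded near a general point of $\{z_i=0\}$.

So $\mathcal R(P)=0$. Distinct monomials of $P$ cannot cancel in a component of $\mathcal R(P)$, so all of them are trivial. ∎

## 6. Derivatives tangent to the divisor

For a tensor $\eta$, let $\|\eta\|_\alpha$ be the supremum over sectors of the $C^\alpha$ norms of its components in the coordinates $w$. Let $C^{2,\alpha}$ denote the space of functions with finite norm
$$\|v\|_{2,\alpha}=\sup(|v|+|dv|)+\|dd^cv\|_\alpha .$$
A Hölder bound for pairs of points at distance at most $c\rho$ implies one for all pairs in a slightly smaller ball. To see this, push both points into the sector along a common direction, in dyadic steps. Proposition 5.1 therefore gives
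$$\|\omega-\omega_\beta\|_{\alpha,B_{1/4}}\le C\varepsilon(\omega).\tag{6.1}$$

The following Schauder estimate is essentially that of [Do, GS, dBE]. We include a proof for our norms.

**Lemma 6.1.** *If $v$ is bounded on $B_1$ and $C^2$ off $D$, then*
$$\|v\|_{2,\alpha,B_{1/2}}\le C\big(\sup|v|+\|\Delta v\|_{\alpha,B_1}\big).$$

*Proof.* We induct on $|I|$; the case $I=\emptyset$ is classical. Normalize the bracket to be $1$, and let $x\in B_{3/4}\setminus D$. As in Proposition 5.1, we may assume that $t=R(x)=R_I(x)$ is small.

The function $g=\Delta v$ satisfies $g=g(0)+O(R^\alpha)$. Lemma 2.2, applied to $v-g(0)R^2/n$, gives $v=P+O(R^{2+\alpha})$, where $P$ has degrees at most $2$ and $\Delta P=g(0)$. Here $dP$ is bounded, and $dd^cP$ is bounded and parallel.

Apply the inductive hypothesis to $t^{-2-\alpha}\delta_t^*(v-P)$ near $\{R=R_I=1\}$. This bounds $dv$, $dd^cv$ and the Hölder seminorm of $dd^cv$ on $B(x,ct)$. The remark preceding (6.1) completes the proof. ∎

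The estimate holds in scale-invariant form on every metric ball, since every point lies well inside a model ball of radius comparable to any prescribed scale. The usual absorption argument with weighted interior norms therefore extends it, as an a priori estimate for $v\in C^{2,\alpha}$, to operators
$$\Delta+\langle a,dd^c\,\cdot\,\rangle+\lambda\qquad\text{with }\|a\|_\alpha+|\lambda|\text{ small}.\tag{6.2}$$

Let $\mathcal V$ consist of the real and imaginary parts of $z_i\partial_{z_i}$ for $i\in I$ and of $\partial_{z_j}$ for $j\notin I$. These fields commute. Their flows are holomorphic, are affine in $w$, and multiply $\omega_\beta^n$ by constants.

**Proposition 6.2.** *Let $\omega=dd^c\varphi\in\mathcal E(K)$ with $|\varphi|\le C$. There is $c>0$ such that $\|Z\varphi\|_{2,\alpha,B_c}\le C_Z$ for every product $Z$ of fields in $\mathcal V$.*

*Proof.* Dilations and elements of $\mathcal G$ preserve the span of $\mathcal V$. By Lemma 4.1 and (6.1), we may therefore assume that $\|\omega-\omega_\beta\|_{\alpha,B_1}+|\lambda|$ is small. Lemma 6.1 bounds $\varphi$ in $C^{2,\alpha}$. We induct on the length $|Z|$, using balls whose radii decrease but stay above $1/2$.

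Let $\xi\in\mathcal V$ have flow $\Phi_\tau$, and write $v^\tau=(\Phi_\tau^*v-v)/\tau$. If $v\in C^{2,\alpha}$, then $v^\tau\in C^{2,\alpha}$, and $\sup|v^\tau|$ is bounded independently of $\tau$.

Subtracting (2.2) from its pullback gives
$$\Big(\int_0^1\Delta_{(1-t)\omega+t\Phi_\tau^*\omega}\,dt+\lambda\Big)\varphi^\tau=h^\tau+\text{const}.$$
The operator has the form (6.2), and the right side is uniformly bounded in $C^\alpha$. Letting $\tau\to0$ bounds $\xi\varphi$ in $C^{2,\alpha}$.

Now assume the result up to length $m\ge1$, and let $v=Z\varphi$ with $|Z|=m$. Differentiating (2.2) gives $(\Delta_\omega+\lambda)v=g$. Here $g$ is the sum of $Zh$, a constant, and $\omega$-contractions of products of forms $dd^cZ'\varphi$ with $|Z'|<m$. By induction, both $\xi g$ and $\mathcal L_\xi\omega$ are bounded in $C^\alpha$. Hence the right side of
$$(\Delta_\omega+\lambda)v^\tau=g^\tau-\tau^{-1}(\Delta_{\Phi_\tau^*\omega}-\Delta_\omega)\Phi_\tau^*v$$
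is uniformly bounded in $C^\alpha$. Apply the a priori estimate and let $\tau\to0$. ∎

**Example 6.3 (sharpness at a crossing).** Let $n=2$ and $\beta_1,\beta_2\in(1/2,1)$, so that $s_*=\gamma_1+\gamma_2$. The function $H=2\operatorname{Re}(z_1\bar z_2)$ is harmonic and lies in $C^{2,\alpha}$. Put
$$\mathcal N(\eta)=\operatorname{tr}\eta-\log\det(1+\eta),$$
which vanishes to second order at $\eta=0$. Let $G$ be the Dirichlet inverse of $\Delta$ on $B_2$, and let $\chi$ be a radial cutoff supported in $B_1$ and equal to $1$ on $B_{1/2}$. For small $\tau>0$, Lemma 6.1 and the contraction principle solve
$$v=G\big(\chi\,\mathcal N(dd^c(\tau H+v))\big),\qquad\|v\|_{2,\alpha,B_1}=O(\tau^2).$$
Then $\omega=dd^c(R^2+\tau H+v)$ satisfies $\omega^2=\omega_\beta^2$ on $B_{1/2}$.

After a diagonal linear change $1+O(\tau^2)$ preserving $\omega_\beta^2$, we may assume that $\omega-\omega_\beta\to0$ at the origin. All trivial monomials with degree in $(2,s_*)$ are pluriharmonic, so Proposition 4.3 needs no further change of coordinates. Thus $\Delta v=\mathcal N(\omega-\omega_\beta)=O(\tau^2R^{2s_*-4})$. By Lemma 2.2, the term of degree $s_*$ in the potential is $\tau H+O(\tau^2)$. For small fixed $\tau$, (4.3) now gives
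$$|\mathrm{Rm}(\omega)|\asymp R^{s_*-4}\asymp|z_1|^{1-2\beta_1}|z_2|^{1-2\beta_2}\qquad\text{as }r_1=r_2\to0.$$

## 7. The asymptotic expansion

Let $E=R\partial_R$ be the generator of the dilations. We first expand at a single point, with uniform constants.

**Lemma 7.1.** *For each $N$ there is a nonzero polynomial $b$ with roots in $\widehat\Lambda$ such that the following holds. If $\omega=dd^c\varphi\in\mathcal E(K)$ and $|\varphi|\le C$, then on $B_c\setminus D$,*
$$\varphi=\Phi+O(R^N),\qquad b(E)\Phi=0.$$

*Proof.* Call a function $g$ *quasi-homogeneous of degree $e$* if $t^{-e}\delta_t^*g$ is a polynomial in $\log t$. Equivalently, a power of $E-e$ annihilates $g$. The coefficients of this polynomial are linear combinations of dilates of $g$, so they have the same local regularity as $g$.

Write $g\in\mathcal O(s)$ if $\|\delta_t^*g\|_\alpha\le Ct^s$ on $\{1/2<R<1\}$ for small $t$. Define $\mathcal O_2(s)$ in the same way using $\|\cdot\|_{2,\alpha}$.

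*Solving for quasi-homogeneous data.* Let $g$ be quasi-homogeneous of degree $e\ge0$ and locally $C^\alpha$ away from the origin. We claim that $\Delta U=g$ has a quasi-homogeneous solution of degree $e+2$, locally $C^{2,\alpha}$ away from the origin. With $\tau=\log R$ and $U=R^{e+2}V$, the equation becomes
$$\big(\partial_\tau^2+(2e+2n+2)\partial_\tau+L\big)V=4R^{-e}g,\qquad L=\Delta_S+(e+2)(e+2n),$$
where $\Delta_S$ is the Riemannian Laplacian of $S$ with form domain $W^{1,2}$. The right side is a polynomial in $\tau$. On $(\ker L)^\perp$, solve for the coefficients of $V$ in descending order by inverting $L$. On the finite-dimensional kernel, integrate in $\tau$, which raises the polynomial degree by one. The coefficients are bounded by Moser's estimate, and Lemma 6.1 gives the stated regularity.

*The induction.* Bounded pluriharmonic functions have Taylor expansions with degrees in $\Lambda$, and $\mathcal G$ commutes with $E$. By Lemma 4.1, (4.1), (6.1) and Lemma 6.1, we may therefore assume $\varphi=R^2+u$ with $u\in\mathcal O_2(2+\alpha)$. Equation (2.2) reads
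$$\Delta u=h-\lambda(R^2+u)+\mathcal N(dd^cu).$$
Suppose $u=U+v$, where $v\in\mathcal O_2(s)$ with $s\ge2+\alpha$, and $U$ is a finite sum of locally $C^{2,\alpha}$ quasi-homogeneous functions with degrees in $2+(\widehat\Lambda\setminus\{0\})$. We start with $U=0$.

The positive elements of $\widehat\Lambda$ exceed $\alpha$, so $U\in\mathcal O_2(2+\alpha)$. Consequently
$$\mathcal N(dd^cu)-\mathcal N(dd^cU)\in\mathcal O(s-2+\alpha).$$
Taylor expansion of $h$ and of $\mathcal N(dd^cU)$ now gives
$$\Delta v=g+\mathcal O(s-2+\alpha),$$
where $g$ is a finite sum of locally $C^\alpha$ quasi-homogeneous functions with degrees in $\widehat\Lambda$.

Solve $\Delta U'=g$ as above, and choose $s'\in(s+\alpha/2,s+\alpha)\setminus\Lambda$. Lemmas 2.2 and 6.1 give
$$v=U'+H+\mathcal O_2(s')$$
with $H\in\mathcal P$ harmonic. The terms of $U'+H$ of degree below $s$ cancel, because $v=O(R^s)$. The other terms have degrees in $2+(\widehat\Lambda\setminus\{0\})$. This is the inductive statement with $s'$ in place of $s$.

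Finitely many steps reach order $N$. At each step, the possible degrees, the powers of the logarithm and all bounds are independent of $\omega$. ∎

**Proof of Theorem C.** The fields $x_i\partial_{x_i},\partial_{\theta_i},\partial_y,\partial_{\bar y}$ are constant linear combinations of those in $\mathcal V$. By Proposition 6.2, $\varphi$ has bounded derivatives of all orders in the variables $(\log x,\theta,y)$. This is the first half of (1.2).

Fix $m$ and a point of the chart with $x_m$ small. Let $q$ be obtained from it by setting $z_1=\dots=z_m=0$. Put $t=c\,r_{m+1}$ if $m<k$, and $t=c$ if $m=k$. In the chart we have $r_j\ge2^{-k}r_{m+1}$ for $m<j\le k$. So $B(q,t)$ is a model ball with singular factors $1,\dots,m$.

Varying $x_m$ alone traces a ray from $q$. After rescaling the ball to unit size, we have $R\asymp x_m$ and $E=x_m\partial_{x_m}$ on this ray.

The rescaled metric lies in $\mathcal E(K)$. By Lemma 2.1, on a smaller ball $\varphi=t^2\varphi'+h'$, where $\varphi'$ is a uniformly bounded potential of the rescaled metric and $h'$ is uniformly bounded and pluriharmonic. Apply Lemma 7.1 to $\varphi'$ and Taylor's theorem to $h'$, both to order $4N$. Along the ray we obtain
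$$\varphi=\Phi+O(x_m^{4N}),\qquad b_N(x_m\partial_{x_m})\Phi=0,$$
where the polynomial $b_N$ and the constant do not depend on the ray.

The function $\Phi$ is a bounded solution of a fixed constant-coefficient equation in $\log x_m$, so all its derivatives in that variable are uniformly bounded. Apply the interpolation inequality
$$\|g\|_{C^j}\le C\|g\|_{C^0}^{1/2}\|g\|_{C^{2j}}^{1/2}$$
to $\varphi-\Phi$ on unit intervals in $\log x_m$. It gives $b_N(x_m\partial_{x_m})\varphi=O(x_m^{2N})$ throughout the chart. Apply it again to this last function, on boxes of fixed size in all the variables $(\log x,\theta,y)$. This gives the second half of (1.2). ∎

## 8. Chern forms

Call a form on $X\setminus D$ *tame* if, near the centre of each adapted chart and for some $e>0$, it has bounded coefficients in the coframe
$$|z_i|^{e}\frac{dz_i}{z_i},\quad|z_i|^{e}\frac{d\bar z_i}{\bar z_i}\quad(i\le k),\qquad dz_j,\quad d\bar z_j\quad(j>k).$$
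For forms with values in $\operatorname{End}TX$, endomorphisms are measured by $\omega$.

Products and traces of tame forms are tame. Tame scalar forms are bounded for a cone metric with small angles, so they are integrable. If $\eta$ and $d\eta$ are tame, the cutoff argument of Lemma 2.1 shows that $d\eta$ is also the derivative of $\eta$ as a current on $X$.

**Proof of Theorem D.** *Step 1: the Levi-Civita connection.* Let $G$ be the matrix of $\omega$ in the coordinates $w$. The flows of $\mathcal V$ are affine in $w$, so Proposition 6.2 bounds $ZG$ in $C^\alpha$ for every $Z$.

Let $\xi$ be the real or imaginary part of $z_i\partial_{z_i}$, with $i\le k$. Over a fixed short time, its flow moves a point a distance $O(r_i)$. So $ZG$ oscillates by $O(r_i^\alpha)$ along the orbit. Since $\xi^2ZG$ is bounded, interpolation gives
$$\xi ZG=O(r_i^{\alpha/2}).$$
If $\xi'$ is a field of the same kind with index $j$, then $\xi\xi'G=O((r_ir_j)^{\alpha/4})$. Hence $\nabla^\omega-\nabla=G^{-1}\partial G$ and the curvature $F^\omega=\bar\partial(G^{-1}\partial G)$ are tame.

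*Step 2: a reference connection.* Give $L_i=\mathcal O(D_i)$ a smooth Hermitian metric and its Chern connection. Let $\sigma_i$ be the defining section, and let $\nu_i:TX\to L_i$ be its covariant derivative. At each point of $D$, the $\nu_i$ belonging to the components through that point are linearly independent.

We can therefore choose neighbourhoods $U_i\supset D_i$ and smooth maps $e_i:L_i\to TX$ over $U_i$ with $\nu_je_i=\delta_{ij}$ on $U_i\cap U_j$. After shrinking the $U_i$, we can also choose a smooth connection $\nabla^0$ on $TX$ for which $\nu_i$ and $e_i$ are parallel on $U_i$. Both conditions are affine and locally solvable, so a partition of unity applies.

Take cutoffs $\chi_i$ supported in $U_i$ and equal to $1$ near $D_i$, and set
$$\nabla^1=\nabla^0-\sum_i(1-\beta_i)\,\partial(\chi_i\log|\sigma_i|^2)\otimes e_i\nu_i .$$
Locally, $TX$ is a $\nabla^0$-parallel direct sum of the relevant $L_i$ and a complement. The modification changes only the connections on the summands $L_i$.

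Near $D_i$, the new curvature of $L_i$ is $\beta_i$ times the old one, so it extends smoothly. By the Poincaré–Lelong formula, the new first Chern form has class $\beta_iD_i$. Thus the Chern character form of $\nabla^1$ is smooth on $X$ and represents
$$\operatorname{ch}(X)+\sum_i(e^{\beta_iD_i}-e^{D_i}).$$
Equivalently, its total Chern form represents $c(X,\beta)$.

Next we check that $\nabla^1-\nabla$ and the curvature $F^1$ are tame near a point $p$. Trivialize $L_i$ so that $\sigma_i=z_i$. Then $\nu_i=dz_i+z_ia_i$ for $i\le k$, with $a_i$ smooth. Complete these forms to a smooth coframe by forms $\nu_j$, $j>k$, that annihilate $e_1,\dots,e_k$. On a sector, use the coframe
$$\hat\nu_i=z_i^{\beta_i-1}\nu_i=\gamma_i\,dw_i+w_ia_i\quad(i\le k),\qquad\hat\nu_j=\nu_j\quad(j>k).$$
The factors $z_i^{\beta_i-1}$ cancel the poles of $\nabla^1$, so its connection matrix in this coframe is smooth across $D$.

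Write $\hat\nu=T\,dw$. Since $dz_l=\gamma_lz_l^{1-\beta_l}dw_l$, the entries of $T$ are sums of smooth functions times products of nonnegative powers of $z_1,\dots,z_k$. The limit of $T$ at $p$ is invertible. So near $p$, the matrices $T^{\pm1}$ are bounded and $dT$ is tame. This proves the claim.

*Step 3: transgression.* By Steps 1 and 2, the global form $B=\nabla^\omega-\nabla^1$ is tame. So is the curvature of $\nabla^1+tB$, which equals
$$(1-t)F^1+tF^\omega-t(1-t)B\wedge B.$$
Hence all Chern–Simons forms are tame. Each Chern form of $\omega$ therefore differs from that of $\nabla^1$ by $d\eta$, where $\eta$ and $d\eta$ are tame.

Likewise $\omega=\omega_0+dd^c\psi$ with $\omega_0$ smooth, and $d\psi$ is tame by Proposition 6.2. Taking products proves the first assertion of the theorem.

Finally, the classical pointwise identity for a Kähler metric is
$$(2(n+1)c_2-nc_1^2)(\omega)\wedge\omega^{n-2}=\frac{(\operatorname{tr}_\omega\operatorname{Ric})^2-(n+2)|\operatorname{Ric}|^2+(n+1)|\mathrm{Rm}|^2}{4\pi^2n(n-1)}\,\omega^n.$$
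When $\operatorname{Ric}=\lambda\omega$, the numerator is $(n+1)|\mathrm{Rm}|^2-2n\lambda^2=(n+1)|\mathrm{Rm}^\circ|^2$. Integrating gives (1.3). ∎

## 9. The equality case

**Proof of Theorem E.** By (1.3), equality holds if and only if $\omega$ has constant holomorphic sectional curvature. The stated models have this property, so it remains to derive the local form from it.

On the universal cover of $B_c\setminus D$ there is a holomorphic local isometry $f$ to the corresponding simply connected complex space form. It is equivariant for a holonomy representation of $\mathbb Z^k$.

Push a compact connected subset of the cover towards the origin by $\delta_t$. Its image under $f$ has diameter $O(t)$ and moves with bounded speed. These images therefore converge to a single point $o$, independent of the subset. The holonomy fixes $o$, and $\operatorname{dist}(f,o)\le CR$.

In standard coordinates centred at $o$, the holonomy consists of commuting unitary matrices, which we diagonalize. The components of $f$ are then
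$$f_a=z_1^{m_{a1}}\cdots z_k^{m_{ak}}\,g_a,\qquad0\le m_{ai}<1,$$
with $g_a$ single-valued. Since $f_a$ is bounded, $g_a$ extends holomorphically across $D$. Moreover,
$$\sum_a\sqrt{-1}\,df_a\wedge d\bar f_a\asymp\omega_\beta.\tag{9.1}$$

Fix $i\le k$ and work near a general point of $D_i$. If $m_{ai}>0$, the derivatives of $f_a$ tangent to $D_i$ tend to zero. By (9.1), at most one index $a$ has $m_{ai}>0$. For every other index, $\partial_{z_i}f_a$ is bounded. Hence there is exactly one such index $a=a(i)$, and (9.1) forces $m_{a(i)i}=\beta_i$.

The bound on $\partial_{z_i}f_b$ for $b\ne a(i)$ also holds near the origin. So $|\partial_{z_i}f_{a(i)}|\ge c|z_i|^{\beta_i-1}$ there. This forces $m_{a(i)j}=0$ for $j\ne i$, and $g_{a(i)}(0)\neq0$.

After relabelling, $f_i=z_i^{\beta_i}g_i$ with $g_i(0)\ne0$ for $i\le k$, and $f_j$ is holomorphic for $j>k$. Applying (9.1) to vectors tangent to the deepest stratum shows that $(\partial_{z_l}f_j(0))_{j,l>k}$ is invertible. Thus
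$$z_i'=z_ig_i^{1/\beta_i}\quad(i\le k),\qquad z_j'=f_j\quad(j>k)$$
are adapted coordinates, and in them $\omega$ has the stated form.

Statements 1 and 2 follow from the existence theorem of [GP] and the identity $2\pi c_1(X,\beta)=\lambda[\omega]$, which is a case of Theorem D. ∎
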